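# Weighted Matroid Intersection with $\tilde O(nr^{2/3}\log W)$ Independence Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find a maximum-weight common independent set of two matroids with $\tilde O(nr^{2/3}\log W)$ independence queries in expectation. This is the first subquadratic bound in this model with logarithmic dependence on the weights. It also improves the best bound for the unweighted problem, $\tilde O(nr^{3/4})$. With rank oracles we give a deterministic algorithm using $\tilde O(n\sqrt r\log W)$ queries.

## 1. Introduction

We are given matroids $M_1,M_2$ on an $n$-element set $E$ and integer weights $w(e)\le W$, where $W\ge2$. The task is to find a common independent set of maximum weight. Let $r$ be the largest size of a common independent set. We count oracle queries, and $\tilde O$ hides factors polylogarithmic in $n$.

| Problem | Oracle | Best previous bound | This paper |
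|---|---|---|---|
| Weighted | independence | $\tilde O(nr\log W)$, Ene–Nguyen [EN26] | $\tilde O(nr^{2/3}\log W)$ |
| Unweighted | independence | $\tilde O(nr^{3/4})$, Blikstad [Bli21] | $\tilde O(nr^{2/3})$ |
| One augmenting path | independence | $\tilde O(n\sqrt r)$, Blikstad et al. [BBMN21] | $\tilde O(nr^{1/3})$ |
| Weighted | rank | $\tilde O(nr^{3/4}\log W)$, Tu [Tu22] | $\tilde O(n\sqrt r\log W)$ |

The bounds in the first three rows are randomized. The bound of [EN26] improved the $\tilde O(n^2\log W)$ bound of [LSW15], but is still quadratic when $r=\Theta(n)$. A pseudopolynomial bound of $\tilde O(nr^{3/4}W)$ follows from [HKK19, Bli21]. Blikstad and Tu [BT24] identified the third row as the remaining obstacle to improving the second.

**Theorem 1.** A randomized algorithm that is always correct finds a maximum-weight common independent set with $\tilde O(nr^{2/3}\log W)$ independence queries in expectation.

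**Theorem 2.** A deterministic algorithm finds a maximum-weight common independent set with $O(n\sqrt r\,\log n\,\log r\,\log(rW))$ rank queries.

Theorem 2 matches the unweighted bound of [CLSSW19] up to logarithms. The third row of the table follows from Theorem 6 below. All our algorithms run in expected polynomial time. We claim the stated bounds only for queries.

### Ideas and credit

Our starting point is the eligibility rule of Mai, Peng, Rao and Vazirani [MPRV17] for flows in small-depth networks, which descends from [GT89, DP14]. Complementary slackness is relaxed by one unit, and the two directions of an arc become eligible at different reduced weights. An augmentation therefore makes every arc it uses ineligible.

We apply this rule to the two copies of each matroid element. We show that the eligible graph then stays acyclic, and that a topological order can be maintained through matroid exchanges. Hence each search of the eligible graph costs $\tilde O(n)$ queries, however deep it goes. The depth of these searches is a main difficulty in [EN26].

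The second ingredient is a shortest-path algorithm for exchange graphs, used for the last $r^{1/3}$ augmentations of each scale.

We also build on the following work.

- Weight splitting is due to Frank [Fra81], and scaling versions to [FZ95, SI95, GX96].
- Our first stage is an auction in the style of [ALT21, BT24, HK26, Ter26].
- Keeping an admissible graph topologically sorted goes back to Goldberg and Tarjan [GoT90].
- The shortest-path algorithm adapts the random pivots of [Fin18, JLS19], the hopset tradeoff of [CFR20], and the smoothing of approximate distances in [RHMGZ23].

The exponents $1/3$ and $2/3$ also occur in recent semi-streaming algorithms for shortest paths and bipartite matching [HLMT26]. A streaming pass reads every arc, which would cost $\Theta(nr)$ queries here. We do not use those results.

## 2. The scaling framework

Write $C(y,T)$ for the fundamental circuit of $y\notin T$ with respect to a base $T$. We use the following standard facts (see [Sch03, Chapters 39–40]).

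- **(F1)** For $x\in T$, the set $T-x+y$ is a base iff $x\in C(y,T)$. A base $T$ is $c$-maximum iff $c(x)\ge c(y)$ for all such exchanges.
- **(F2)** For $X\subseteq T$, the set $(T\setminus X)+y$ is independent iff $X$ meets $C(y,T)$. So binary search finds the first element of $X\cap C(y,T)$ in any given order with $O(\log r)$ queries [CLSSW19, Ngu19].
- **(F3)** Let $T$ be a $c$-maximum base, let $A$ lie in some $c$-maximum base, and let $e\notin A$. Then $A+e$ lies in a $c$-maximum base iff $\{x\in T:c(x)>c(e)\}\cup\{x\in A:c(x)=c(e)\}\cup\{e\}$ is independent. (A proof is in [EN26].)
- **(F4)** Let $T$ be $c$-maximum, let $y\notin T$, and let $x$ be a lightest element of $C(y,T)-y$. After $c(y)$ is increased, the heavier of $T$ and $T-x+y$ is maximum. If $y$ is a loop, $T$ stays maximum.
- **(F5)** If the valid exchanges between $X\subseteq T$ and a set $Y$ disjoint from $T$ contain exactly one perfect matching, then $(T\setminus X)\cup Y$ is a base.

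**Reduction to common bases.** Delete the elements of negative weight. Greedily find a maximal common independent set. Its size $r_0$ is at least half the maximum, and we may assume $r_0\ge1$. Add $2r_0$ elements of weight zero that are free in both matroids, and truncate both matroids to rank $2r_0$.

This increases $n$ and $r$ by at most constant factors. From now on both matroids have rank $r\ge2$, a common base is known, and we seek a maximum-weight common base.

**Scales.** A *solution* for an integer vector $u$ is a triple $(B,a,b)$ in which $a,b$ are integer vectors, $B$ is an $a$-maximum base of $M_1$ and a $b$-maximum base of $M_2$, and $\|a+b-u\|_\infty\le2$.

In a solution, $u(B)\ge u(B')-4r$ for every common base $B'$. So a solution for $(4r+1)w$ gives an optimal base.

Let $w_j=\lfloor(4r+1)w/2^j\rfloor$. For some $j=O(\log(rW))$ we have $w_j=0$, and any common base with $a=b=0$ is a solution. It remains to turn a solution $(B^\circ,a',b')$ for $w_{j+1}$ into one for $u=w_j$. We call this task a *scale*.

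Put $a^0=2a'$ and $b^0=u-a^0$. Then $\|b^0-2b'\|_\infty\le5$. So all bases $S_1$ of $M_1$ and $S_2$ of $M_2$ satisfy
$$a^0(S_1)+b^0(S_2)\le u(B^\circ)+10r. \tag{1}$$

A *state* consists of bases $S_1,S_2$ and nonnegative integer vectors $p,q$. Writing $a=a^0-p$ and $b=b^0+q$, we require:

- **(I1)** $S_1$ is $a$-maximum in $M_1$, and $S_2$ is $b$-maximum in $M_2$.
- **(I2)** $\|p-q\|_\infty\le2$.
- **(I3)** $q=0$ on $S_2\setminus S_1$.

Its *deficiency* is $D=|S_1\setminus S_2|$. A state with $D=0$ gives a solution for $u$. The greedy algorithm gives an initial state with $p=q=0$.

**Lemma 3.** In every state, $p(S_1\setminus S_2)\le14r$.

*Proof.* By (I1) and (I2), $a(S_1)+b(S_2)\ge(a+b)(B^\circ)\ge u(B^\circ)-2r$. With (1), this gives $p(S_1)-q(S_2)\le12r$. By (I2) and (I3), the left side is at least $p(S_1\setminus S_2)-2r$. ∎

Three stages reduce the deficiency to $r^{2/3}$, then to $r^{1/3}$, then to $0$.

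## 3. Stage 1: an auction

**Lemma 4.** For $1\le\Delta\le r$, we can reach a state with $D\le\Delta$ and $q-p\in\{0,1\}^E$ using $O((r/\Delta)^2\,n\log r)$ queries.

*Proof.* Let $k=\lceil28r/\Delta\rceil$. Start from the initial state, and repeat the following round while $D>\Delta$.

Set $I=S_1\cap S_2$ and $J=X=\emptyset$. Consider each $e\in E\setminus I$ once. Skip $e$ unless $(I\cup J)+e$ lies in an $a$-maximum base of $M_1$. If it does, apply the first rule that fits.

1. If $e\in S_2$, add $e$ to $J$.
2. If $p(e)=k$, add $e$ to $J$.
3. Otherwise set $q(e)=p(e)+1$ and update $S_2$ by (F4), exchanging only for a strict gain. Add $e$ to $J$ if it enters $S_2$, and to $X$ if it does not.

Finally, replace $S_1$ by an $a$-maximum base containing $I\cup J$, and then increase $p$ by one on $X$. By (F2) and (F3), a round costs $O(n\log r)$ queries.

*Invariants.* After each round, $q-p\in\{0,1\}^E$ and $p,q\le k$. No element of the new $S_1$ was skipped, so $S_1\setminus(I\cup J)\subseteq X$.

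Suppose that increasing $p$ creates an improving exchange $S_1-x+y$. By integrality, $x\in X$, $y\notin X$, and $a(x)=a(y)$ before the increase. Then $(I\cup J)+y$ lay in an $a$-maximum base, so $y$ was not skipped. Hence $y\in J\cup X$, a contradiction. This proves (I1).

The new $S_2$ lies in the union of the old $S_2$ and $J$, and it avoids $X$. So $S_2\setminus S_1$ only shrinks, and $q$ is unchanged on what remains. This proves (I3).

*Number of rounds.* In a round that starts with deficiency $D$, the value $a(S_1)$ falls by exactly $D-|J|$. Since $p\le k$, these drops total at most $rk$. We count the additions to $J$ by rule.

- Rule 1 removes an element from $S_2\setminus S_1$, so it applies at most $r$ times in all.
- Rule 2 leaves $e\in S_1\setminus S_2$ with $p(e)=k$ at the end of the round. By Lemma 3 it applies at most $14r/k\le\Delta/2$ times per round.
- Each addition by rule 3 raises $b(S_2)$, which never falls. Since $q\le k$, there are at most $rk$ of these in all.

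So the number $t$ of rounds satisfies $t\Delta\le2rk+r+t\Delta/2$. Hence $t=O(r^2/\Delta^2)$. ∎

## 4. Stage 2: an acyclic eligible graph

### The exchange graph

Let $V=E\times\{1,2\}$. The two nodes of an element form a *pair*, and $\bar v$ denotes the partner of $v$. On $V$ consider the matroid $M_1\oplus M_2^*$, where $M_2^*$ is the dual of $M_2$. Define
$$T=(S_1\times\{1\})\cup((E\setminus S_2)\times\{2\}),\qquad c(e,1)=a(e),\qquad c(e,2)=-b(e).$$
Then (I1) says that $T$ is a $c$-maximum base. To *lower* a node is to decrease its $c$-value, that is, to increase $p(e)$ or $q(e)$.

The pair of $e$ is *full* if both its nodes are in $T$, which means $e\in S_1\setminus S_2$. It is *empty* if neither is, which means $e\in S_2\setminus S_1$. Otherwise it is *split*. Nodes of full pairs are *sources*, and nodes of empty pairs are *sinks*.

For $x\in T$ and $y\notin T$, there is an *exchange arc* $x\to y$ if $T-x+y$ is a base. Its length is $c(x)-c(y)\ge0$, and it is *tight* if this length is zero. Explicitly, the exchange arcs are:

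- $(f,1)\to(e,1)$, for $e\notin S_1$ and $f\in C(e,S_1)-e$ in $M_1$;
- $(e,2)\to(f,2)$, for $e\notin S_2$ and $f\in C(e,S_2)-e$ in $M_2$.

Call the $2r$ nodes of $(S_1\times\{1\})\cup(S_2\times\{2\})$ the *core*. Every exchange arc joins a core node and a non-core node. By (F2), one query tells whether a given non-core node has an arc to, or from, a given set of core nodes.

**Lemma 5.** From a state with deficiency $D_0$ and $q-p\in\{0,1\}^E$, we can reach a state with deficiency at most $D_1\ge1$ using $O((D_0+r/D_1)\,n\log r)$ queries.

*Proof.* Let $h(v)$ be the amount by which $v$ has been lowered during this stage. The *eligible* arcs are:

- the tight exchange arcs;
- the *link* $y\to\bar y$ of each split pair with $y\notin T$ and $h(y)=h(\bar y)+1$.

The second rule is the asymmetric one: reversing an eligible link gives an ineligible link. We maintain two more invariants.

- **(J1)** $|h(v)-h(\bar v)|\le1$ on every pair, and $h(v)=h(\bar v)$ on full and empty pairs.
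- **(J2)** We know a linear order $\prec$ on $V$ in which every eligible arc goes forward.

Note that (J1) implies (I2). Initially no link is eligible, so any order with $T$ first satisfies (J2).

*Search.* Each iteration computes the set $R$ of nodes reachable from the sources by eligible arcs. Mark the sources and go through the nodes in the order $\prec$.

- At a non-core node $(e,1)$, mark it if it has a tight arc from a marked node. This takes one query.
- At a marked non-core node $(e,2)$, find and mark its unmarked tight out-neighbours by binary search.
- At a marked node, also follow its link if that is eligible. This takes no query.

By (J2) this marks exactly $R$. It costs $O(n+r\log r)$ queries.

*Case A: $R$ contains no sink.* Lower every node of $R$ by one. Move $R$ to the front of $\prec$, keeping the order within $R$ and within $V\setminus R$.

No tight arc left $R$, so (I1) is preserved. No sink is lowered, so (I3) is preserved.

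Consider a split pair with $y\notin T$. The only possible arc into $\bar y$ is the link, so $\bar y\in R$ implies $y\in R$. If $y\in R$ and $\bar y\notin R$, the link was ineligible, so $h(y)\le h(\bar y)$ before the step. Full pairs lie inside $R$ and empty pairs lie outside it. Thus (J1) is preserved.

Exchange arcs entering $R$ now have positive length, and no link enters $R$. Eligibility within $R$ and within $V\setminus R$ is unchanged. Thus (J2) is preserved.

*Case B: $R$ contains a sink.* Move $V\setminus R$ to the front of $\prec$. This preserves (J2), since no eligible arc leaves $R$.

Starting at a sink in $R$, repeatedly step to the $\prec$-last eligible in-neighbour, until a source is reached. This walk stays in $R$. It takes one backward sweep through $\prec$, with at most one query per node. It gives a path
$$x_1\to y_1\to x_2\to\dots\to x_m\to y_m,\qquad x_{i+1}=\bar y_i, \tag{2}$$
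where $x_1$ is a source, $y_m$ is a sink, and each $x_i\to y_i$ is a tight exchange arc.

Let $T'$ be $T$ with every $x_i$ replaced by $y_i$. In $\prec$, move each $y_i$ to just before $x_i$.

To check the invariants, list $T$ as $t_1,t_2,\dots$ by decreasing $c$, breaking ties by $\prec$. Let $F_j$ be the span of $t_1,\dots,t_j$. For a non-loop $y$, let $j(y)$ be the least $j$ with $y\in F_j$. If $y\notin T$, then $t_{j(y)}$ is the last listed element of $C(y,T)$.

By the choice of the path, $t_{j(y_i)}=x_i$. Let $t'_1,t'_2,\dots$ be the list with each $x_i$ replaced by $y_i$. Then $t'_j\in F_j\setminus F_{j-1}$ for all $j$, so by induction $t'_1,\dots,t'_j$ is a base of $F_j$. Hence $T'$ is a base. It has the same weight as $T$, so (I1) holds. The new list is still sorted by $c$ and then by $\prec$.

Now let $x\to y$ be a tight exchange arc for $T'$, and put $j=j(y)$. The circuit $C(y,T')$ lies in $\{t'_1,\dots,t'_j,y\}$ and contains $t'_j$. Hence
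$$c(y)=c(x)\ge c(t'_j)\ge c(y).$$
Equality holds throughout, so $x\preceq t'_j$. If $y=x_i$ for some $i$, then $t'_j=y_i\prec y$. Otherwise $t_j\to y$ was a tight arc for $T$, so $t'_j\preceq t_j\prec y$. In both cases $x\prec y$.

The links on the path have been reversed and are now ineligible. The two end pairs become split, and their links are ineligible by (J1). All other links are unaffected. So (J2) holds.

No pair becomes full or empty, so (I3) and (J1) hold. The deficiency drops by one.

*Number of iterations.* Case B occurs at most $D_0$ times. A full pair has been full throughout the stage, so it was lowered in every occurrence of Case A. By Lemma 3, Case A occurs at most $14r/D_1$ times while $D>D_1$. ∎

## 5. Stage 3: shortest augmenting paths

A *hidden digraph* has $N$ vertices, of which $\rho$ form the *core*. Some arcs are *known*. The other arcs are *hidden*, and each of them joins a core vertex and a non-core vertex.

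For every ordered pair, we know the length that its hidden arc would have if present. A query names a non-core vertex $v$, a set $X$ of core vertices and a direction. It asks whether a hidden arc joins $v$ and $X$ in that direction. We ignore pairs whose length would be negative, since they will never be arcs.

**Scans.** In a *scan* we keep a set of *wanted* pairs, which may shrink but never grows. For each non-core vertex and each direction, we ask whether some wanted pair there is a hidden arc. If so, we find one by binary search, drop that pair and possibly others, and ask again.

At the end no wanted pair is a hidden arc. A scan costs $O(N)$ queries, plus $O(\log N)$ for each arc found.

**Theorem 6.** Consider a hidden digraph with integer lengths in $[0,U]$, where $1\le U\le N^{O(1)}$. Suppose a vertex $s$ has known arcs to all other vertices. A randomized algorithm that is always correct finds all distances and shortest paths from $s$ with $\tilde O(N\rho^{1/3})$ queries in expectation.

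We prove this in Section 6.

**Lemma 7.** In a state with $D>0$, the deficiency can be reduced by one using $O(n\log n)$ queries and one shortest-path computation as in Theorem 6, with $N=2n+1$, $\rho=2r$ and $U=14r+1$.

*Proof.* The hidden arcs are the exchange arcs, with lengths capped at $U$. Join the two nodes of each pair by known arcs of length zero in both directions. Add a vertex $s$ with known arcs of length zero to the sources and of length $U$ to all other nodes.

Let $d(v)$ be the distance from $s$, and let $d^*$ be its minimum over the sinks. Lower each node $v$ by $\max(0,d^*-d(v))$.

An exchange arc $x\to y$ of length $\ell$ now has length $\ell+\min(d(x),d^*)-\min(d(y),d^*)\ge0$. Partners are lowered equally, and sinks are not lowered. So we again have a state.

Sources were lowered by $d^*$, so Lemma 3 gives $d^*<U$. A shortest path to a nearest sink therefore begins with an arc from $s$ to a source and uses no capped arc. All its exchange arcs are now tight. Its part from the last source to the next sink has the form (2).

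Whenever there is a tight arc $x_i\to y_j$ with $i<j$, use it to shorten the path. The set of such candidate pairs only shrinks, and each use removes nodes. So one scan, with $O(n\log n)$ queries, leaves a path of the form (2) with no such arc.

Any perfect matching of exchange arcs between the remaining $x_i$ and $y_i$ has total length $\sum c(x_i)-\sum c(y_i)=0$. So it uses only tight arcs $x_i\to y_j$, and these have $j\le i$. It must therefore match each $x_i$ to $y_i$.

By (F5), replacing the $x_i$ by the $y_i$ gives a base of the same weight. The two end pairs become split, and no pair becomes full or empty. ∎

**Proof of Theorem 1.** In each scale, apply Lemma 4 with $\Delta=r^{2/3}$ and then Lemma 5 with $D_1=r^{1/3}$. Each costs $O(nr^{2/3}\log r)$ queries. Then apply Lemma 7 at most $r^{1/3}$ times, at expected cost $\tilde O(nr^{1/3})$ each. There are $O(\log(rW))$ scales. ∎

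## 6. Shortest paths in hidden digraphs

This section proves Theorem 6, and its notation is local. Let $C$ be the core, let $K=\lceil\rho^{1/3}\rceil$, and let $d$ denote distance. A hidden arc is *unseen* until we find it.

The plan is to find enough arcs that every distance is nearly attained by a walk with $\tilde O(K)$ unseen arcs. Then $\tilde O(K)$ rounds of Bellman–Ford suffice.

### 6.1 Pivots

A vertex $z$ and a cap $B$ define two *features*:
$$x\mapsto\min(d(z,x),B)\qquad\text{and}\qquad x\mapsto-\min(d(x,z),B).$$
Let $\delta_z^B(x,y)$ be the larger value of $|g(x)-g(y)|$ over these two features $g$.

Each feature satisfies $g(y)\le g(x)+d(x,y)$ and takes values in an interval of length $B$. This and the definition give three properties.

- **(P1)** Along a walk of length $\lambda$, a feature has total variation at most $2\lambda+B$.
- **(P2)** If $v$ lies on a walk of length $\lambda$ from $x$ to $y$, then $\delta_z^B(x,v)$ and $\delta_z^B(v,y)$ are at most $\delta_z^B(x,y)+\lambda$.
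- **(P3)** If $\delta_z^B(x,y)\le t$ and $d(x,z)+t<B$, then $d(y,z)\le d(x,z)+t$. The same holds for distances from $z$.

Let $Q$ be a walk of length at most $\sigma$, possibly a single vertex. Let $B\ge5\sigma>0$, and let $Z\subseteq Y$ be vertex sets.

- A vertex $a\in Y$ is a *$\sigma$-follower* of $Q$ if some $x\in Q$ has $\min(d(x,a),d(a,x))\le\sigma$ and $\delta_z^B(x,a)\le\sigma$ for all $z\in Z$.
- A vertex $z$ is a *$\sigma$-bridge* of $Q$ if $d(Q,z)\le4\sigma$ and $d(z,Q)\le4\sigma$.

**Lemma 8.** Fix $Q$ and $Y$. Let $Z$ contain each vertex of $Y$ independently with probability $\theta$. Then
$$\mathbb E\big[\,\#\{\sigma\text{-followers of }Q\}\cdot\mathbf 1\{Z\text{ contains no }\sigma\text{-bridge of }Q\}\,\big]\le4/\theta.$$

*Proof.* We show that the followers with $d(x,a)\le\sigma$ contribute at most $2/\theta$. The other case follows by reversing all arcs.

Let $Y^+=\{a\in Y:d(Q,a)\le\sigma\}$. Order $Y^+$ by the last position on $Q$ from which $a$ is within distance $\sigma$, breaking ties arbitrarily. For $a$ before $a'$, say that $a$ *beats* $a'$ if $d(a,a')\le3\sigma$, and that $a'$ beats $a$ otherwise. This tournament does not depend on $Z$.

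Suppose $Z$ contains no bridge. We claim that no follower is beaten by a vertex of $Z$. Let $a$ come before $a'$.

- Suppose $a'\in Z$, and $a$ is a follower via $x$. The ordering gives $d(x,a')\le2\sigma$. By (P3), $d(a,a')\le3\sigma$, so $a'$ does not beat $a$.
- Suppose $a\in Z$ beats $a'$, and $a'$ is a follower via $x'$. By (P3), $d(a,x')\le4\sigma$. Then $a$ is a bridge, a contradiction.

Among any $i$ vertices of a tournament, one is beaten by at least $(i-1)/2$ others. So the expected number of vertices beaten by no vertex of $Z$ is at most $\sum_{i\ge1}(1-\theta)^{\lceil(i-1)/2\rceil}\le2/\theta$. ∎

### 6.2 Learning short walks

**Lemma 9.** Suppose all lengths are positive integers. Let $1/\varepsilon\ge60$ and $\tau=\varepsilon L$ be positive integers. There is a procedure that uses $O(NL+NK\log L\log N)$ queries in expectation and has the following property.

For each fixed walk $P$ of length $\ell(P)\le L$, with probability at least $1/2$, the procedure leaves a walk with the same ends that has length at most $\ell(P)+52\tau$ and at most $\gamma=O(K\varepsilon^{-2}\log L)$ unseen arcs.

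*Proof.* A *search* has a root, a direction, a radius and a set of allowed vertices. It labels the vertices within that radius in the induced subgraph by their distances, and finds shortest paths for them.

Any number of searches of radius at most $R$ can share $R$ scans. In step $t$, each search first uses the known arcs to give label $t$ to unlabelled vertices. We then scan, wanting each pair that would give label $t$ to an unlabelled allowed vertex in some search. Since lengths are positive, the wanted set only shrinks during this scan. Every arc found creates a label. So the cost is $O(NR)$, plus $O(\log N)$ per label.

**Step 1.** Sample $Z_1\subseteq C$ at rate $K^{-2}$. Search from and to each $z\in Z_1$ in the whole graph, with radius $2L$. We now know the pseudometric
$$\delta(x,y)=\max_{z\in Z_1}\delta_z^{2L}(x,y),$$
which is zero if $Z_1$ is empty.

**Step 2.** Independently sample $Z_2\subseteq C$ at rate $K^{-1}$. Call $z\in Z_2$ *active* unless some $z'\in Z_1$ has both $d(z,z')\le25\tau$ and $d(z',z)\le25\tau$. Search from and to each active $z$ inside $\{y:\delta(z,y)\le5\tau\}$, with radius $2\tau$. By (P2):

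> $(*)$ If $z$ is active and $\delta(z,y)\le3\tau$, then for each of $d(z,y)$ and $d(y,z)$ we learn whether it is at most $2\tau$. If it is, we learn its value and a shortest path.

**Step 3.** The *tolerances* are the numbers $\sigma=\varepsilon2^j$ with $1\le2^j<2\tau$. There are $O(\log L)$ of them, and each has $5\sigma\le\tau$.

For a non-core vertex $v$, put $Y_v=\{a\in C:\delta(v,a)\le\tau\}$ and $Z_v=Z_2\cap Y_v$. Call $(v,\sigma)$ *blocked* if some $z\in Z_v$ is inactive or is a $\sigma$-bridge of $v$.

Perform one scan. For each unblocked $(v,\sigma)$, want those pairs $(v,a)$ and $(a,v)$ of length at most $\sigma$ for which
$$a\in Y_v\quad\text{and}\quad\delta_z^{5\sigma}(v,a)\le\sigma\ \text{ for all }z\in Z_v. \tag{3}$$
Here $\delta(z,a)\le2\tau$, so by $(*)$ all these conditions can be evaluated without queries.

**Cost.** Step 1 creates $O(NK)$ labels in expectation.

Suppose a search rooted at $z$ labels $y$ in Step 2. Then $z$ is a $5\tau$-follower of $y$, with $Y=C$, $Z=Z_1$ and $B=2L$. Also $Z_1$ contains no $5\tau$-bridge of $y$, since otherwise $z$ would be inactive by (P3). By Lemma 8 and the independence of $Z_2$, in expectation at most $4K^2/K=4K$ roots label $y$.

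For Step 3, condition on $Z_1$. Each arc found for $(v,\sigma)$ joins $v$ to a $\sigma$-follower of $v$, with $Y=Y_v$, $Z=Z_v$ and $B=5\sigma$. Moreover, $Z_v$ contains no $\sigma$-bridge of $v$. By Lemma 8, there are $O(K)$ such arcs in expectation for each $(v,\sigma)$. This proves the query bound.

**The easy case.** Write $P=x_0,\dots,x_m$. Call $Z_1$ *easy* if some $z\in Z_1$ has
$$d(x_0,z)+d(z,x_m)\le\ell(P)+52\tau.$$
The right side is at most $2L$. So in this case Step 1 finds a suitable walk with no unseen arcs.

Assume from now on that $Z_1$ is not easy. This has two consequences.

- **(H1)** No subwalk of $P$ of length at most $\tau$ has a $5\tau$-bridge in $Z_1$. Such a bridge would give a detour of at most $41\tau$.
- **(H2)** Every $z\in Z_2$ with $\delta(z,x_i)\le\tau$ for some $i$ is active. Otherwise, by (P3), some vertex of $Z_1$ would be within $26\tau$ of $x_i$ in both directions.

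**Segments and pieces.** Greedily partition the indices $0,\dots,m$ into *segments*, which are maximal intervals whose subwalks have length at most $\tau$. There are at most $1/\varepsilon+1$ segments. Greedily partition each segment into *pieces*, which are maximal intervals of $\delta$-diameter at most $\tau$.

If a piece is not last in its segment, then some feature of Step 1 varies by more than $\tau$ over that piece and the next arc. By (P1), each of these $2|Z_1|$ features has total variation at most $4L$. So there are $O((|Z_1|+1)/\varepsilon)$ pieces.

For an index $i$, let $\nu(i)\ge i$ be the last index $j$ in its segment with $\delta(x_i,x_j)\le2\tau$. Note that $\nu(i)$ is at or beyond the end of the piece of $i$. Let $\lambda_i\le\tau$ be the length of $P$ from $i$ to $\nu(i)$. Let $\sigma_i$ be the least tolerance with $\sigma_i\ge\varepsilon\lambda_i$.

> $(**)$ Let $A$ be a set of indices in one segment, pairwise within $\delta$-distance $2\tau$, all with $\sigma_i=\sigma$. Then all but two of the arcs of $P$ at these indices lie in one subwalk of length at most $\sigma/\varepsilon$.

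Indeed, $A\subseteq[i,\nu(i)]$ for $i=\min A$.

**The new walk.** Call $i$ a *jump index* if $x_i$ is non-core and $(x_i,\sigma_i)$ is blocked. By (H2), $x_i$ then has an active $\sigma_i$-bridge $z\in Z_{x_i}$.

Since $z\ne x_i$, we have $4\sigma_i\ge1$. So $\sigma_i$ is not the smallest tolerance, and $\sigma_i<2\varepsilon\lambda_i$. In particular, $\nu(i)>i$.

We also have $\delta(z,x_{\nu(i)})\le3\tau$ and $d(z,x_{\nu(i)})\le4\sigma_i+\lambda_i\le2\tau$. By $(*)$, we have found a walk from $x_i$ through $z$ to $x_{\nu(i)}$ of length at most $\lambda_i+8\sigma_i\le(1+16\varepsilon)\lambda_i$.

Build $P'$ starting from index $0$. At a jump index $i$, take this walk to $\nu(i)$. At any other index, take the next arc of $P$. Then $\ell(P')\le\ell(P)+16\tau$.

**Counting unseen arcs.** Every unseen arc of $P'$ is an arc of $P$ whose tail is not a jump index. For each piece, at most one such arc leaves the piece, and at most one lies inside it and enters a jump index.

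Every other unseen arc lies inside a piece, and its non-core end $x_i$ has $(x_i,\sigma_i)$ unblocked. Its core end $a$ belongs to $Y_{x_i}$. Step 3 can have missed it for only two reasons.

*(a) Its length exceeds $\sigma_i$.* By $(**)$, there are at most $1/\varepsilon+2$ such arcs for each piece and each tolerance.

*(b) Some $z\in Z_{x_i}$ violates (3).* Fix the segment, the vertex $z$ and the tolerance $\sigma=\sigma_i$. The indices concerned are all within $\delta$-distance $\tau$ of $z$, so $(**)$ applies. On the resulting subwalk, each feature of $z$ with cap $5\sigma$ has variation at most $2\sigma/\varepsilon+5\sigma$, by (P1). So there are $O(1/\varepsilon)$ such arcs.

It remains to count the vertices $z$ that occur in (b) for one segment. A feature of such a $z$ differs on $x_i$ and $a$. So $z$ is within distance $5\sigma\le\tau$ of one of these two vertices, in some direction. It is also within $\delta$-distance $2\tau$ of both. Hence $z$ is a $5\tau$-follower of the segment with respect to $Z_1$.

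Count zero when $Z_1$ is easy. By (H1), Lemma 8 and the independence of $Z_2$, the expected number of such $z\in Z_2$ is at most $4K$ per segment.

Since $\mathbb E|Z_1|\le K$, each of (a) and (b) contributes $O(K\varepsilon^{-2}\log L)$ unseen arcs in expectation. Markov's inequality completes the proof. ∎

### 6.3 All walks

**Lemma 10.** Let the lengths be nonnegative integers bounded by $N^{O(1)}$. Let $0<\eta<1$ with $1/\eta=O(\log N)$. Using $\tilde O(NK)$ queries in expectation, we can achieve the following with probability at least $1/2$. Whenever $d(u,v)<\infty$, there is a $u$–$v$ walk of length at most $(1+\eta)d(u,v)$ with at most $\beta=\tilde O(K)$ unseen arcs.

*Proof.* Let $t=\lceil\log_{4/3}N\rceil$. Choose an integer $1/\varepsilon=O(t/\eta)$ with $(1+157\varepsilon)^t\le1+\eta$. Put $m=2\beta+1$ and $L=3m/\varepsilon$. The bound $\gamma$ in Lemma 9 depends on $\beta$ only through $\log L$. So we can choose an integer $\beta=O(K\varepsilon^{-2}\log N)$ with $\gamma\le\beta/2$.

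We perform $t$ rounds. Let $H$ be the graph of arcs known or found before the current round. For $\mu>0$, define a hidden digraph $G_\mu$ as follows.

- Each hidden arc of length $\ell$ gets length $\lfloor\ell/\mu\rfloor+1$.
- Each pair with $d_H(u,v)<\infty$ gets a known arc of length $\lfloor d_H(u,v)/\mu\rfloor+1$.

Let $\Lambda=N^{O(1)}$ be a positive integer bounding the length of every simple path. For each power of two $\mu\in(\varepsilon/(2m),\,\varepsilon\Lambda/m]$, run Lemma 9 on $G_\mu$ independently $O(\log N)$ times. The expected cost over all rounds is $\tilde O(NK)$.

Fix $u,v$ and a shortest $u$–$v$ path among those with at most $\beta$ arcs outside $H$. Let $\lambda$ be its length, and let $\lambda'=\max(\lambda,1)$. Take the $\mu$ in $(\varepsilon\lambda'/(2m),\,\varepsilon\lambda'/m]$.

Contracting the maximal $H$-subpaths gives a walk in $G_\mu$ with at most $m$ arcs. Its length is at most $\lambda/\mu+m\le L$. With probability at least $1-N^{-5}$, some run leaves a $u$–$v$ walk in $G_\mu$ of length at most $\lambda/\mu+157m$ with at most $\beta/2$ unseen arcs.

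In the original graph, this walk has length at most $\lambda+157\varepsilon\lambda'$. That is at most $(1+157\varepsilon)\lambda$ when $\lambda\ge1$. When $\lambda=0$, the length is zero by integrality. With probability at least $1/2$, this succeeds for all pairs in all rounds.

Now take a walk with $h>\beta$ unseen arcs at the start of a round. Cut it into $\lfloor h/\beta\rfloor$ subwalks with $\beta$ unseen arcs each, and a remainder. Replace each of those subwalks as above. This leaves at most $3h/4$ unseen arcs and multiplies the length by at most $1+157\varepsilon$.

A shortest path starts with $h<N$, so $t$ rounds suffice. ∎

### 6.4 Proof of Theorem 6

**Relaxation.** After applying Lemma 10, let $H$ be the graph of known and found arcs. Let $d^\beta(u,v)$ be the least length of a $u$–$v$ walk with at most $\beta$ arcs outside $H$. Given labels $\varphi$ and a number $\alpha>0$, we can compute
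$$v\mapsto\min_u\big(\varphi(u)+\alpha\,d^\beta(u,v)\big), \tag{4}$$
together with walks attaining it, using $\tilde O(N\beta)$ queries in expectation.

To do so, run $\beta$ Bellman–Ford rounds on the hidden arcs. Before and after each round, close the labels under $H$, which needs no queries. Within a round the tail labels are frozen, and the best incoming arcs are found as follows.

- A non-core vertex finds its best incoming hidden arc by one binary search.
- For core heads, visit the non-core tails in uniformly random order. At each tail, find all hidden arcs that strictly improve the current value of their head. Each head is improved $O(\log N)$ times in expectation.

**Phases.** We keep an integer potential $\pi\ge0$ with $\pi(s)=0$, initially zero. It is *feasible*: every arc has reduced length $\ell(u,v)+\pi(u)-\pi(v)\ge0$. Let $d_\pi$ denote reduced distance, so that $d_\pi(s,v)=d(s,v)-\pi(v)\in[0,U]$. Each phase will halve all the values $d_\pi(s,v)$.

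Choose an integer $J=O(\log N)$ with $2^J>JU$. Apply Lemma 10 to the reduced lengths with $\eta=1/(4J)$. Set $\varphi_0(s)=0$, and $\varphi_0(v)=JU$ for $v\ne s$. For $j=1,\dots,J$, obtain $\varphi_j$ from $\varphi_{j-1}$ by (4), using the reduced lengths and $\alpha=J+j$.

By induction, $\varphi_j$ is integral, $\varphi_j(s)=0$, and $\varphi_j(v)\ge J\,d_\pi(s,v)$. If Lemma 10 succeeded, we claim that for all $u,v$,
$$\varphi_j(v)\le\varphi_j(u)+(J+j)\,d_\pi(u,v)+e_j,\qquad\text{where }e_j=JU/2^j. \tag{5}$$

This is clear for $j=0$. For $j\ge1$, let
$$\varphi^*(v)=\min_u\big(\varphi_{j-1}(u)+(J+j)\,d_\pi(u,v)\big).$$
By the triangle inequality, $\varphi^*$ satisfies (5) with no error term. A minimizer $u$ satisfies
$$\varphi_{j-1}(u)+(J+j)\,d_\pi(u,v)\le\varphi_{j-1}(v)\le\varphi_{j-1}(u)+(J+j-1)\,d_\pi(u,v)+e_{j-1},$$
so $d_\pi(u,v)\le e_{j-1}$. Hence $\varphi^*\le\varphi_j\le\varphi^*+2J\eta\,e_{j-1}=\varphi^*+e_j$. This proves (5).

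Since $e_J<1$, integrality removes the error term for $j=J$. So the potential $\pi+\lceil\varphi_J/(2J)\rceil$ is feasible. It at least halves every $d_\pi(s,v)$.

We check its feasibility on the known arcs directly, and on the hidden arcs with $O(N)$ queries. If the check fails, we repeat the phase with the old potential. The expected number of attempts is at most two.

After $O(\log(U+1))$ phases, $\pi=d(s,\cdot)$. To obtain paths, apply Lemma 10 once more and compute (4) from $s$ alone. Repeat until every vertex is reached by a walk of reduced length zero. Removing cycles from these walks gives shortest paths. ∎

## 7. Rank oracles

**Proof of Theorem 2.** We use the exchange graph of Section 4. For $f\in S_1$ and $Y\subseteq E\setminus S_1$, some $e\in Y$ makes $S_1-f+e$ a base iff $(S_1-f)\cup Y$ has rank $r$. Together with (F2), this lets every node test with one query whether it has an exchange arc into a given set. Finding such an arc takes $O(\log n)$ queries.

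*Auction.* Begin each scale with the sequential auction of [SI95, Tu22]. Let $k=\lceil\sqrt r\rceil$. While some $e\in S_1\setminus S_2$ has $p(e)<k$, do the following.

1. Let $x=(e,2)$ if $q(e)=p(e)$, and let $x=(e,1)$ otherwise.
2. Look for a tight arc $x\to y$. If there is one, replace $T$ by $T-x+y$.
3. Lower $x$ by one.

If an exchange was made, the new base has the old maximum weight and avoids $x$. If not, all arcs leaving $x$ had length at least one. So (I1) is preserved in both cases.

Also, $q-p\in\{0,1\}^E$ throughout. No pair becomes empty and no empty pair is lowered, so (I3) holds. There are at most $2nk$ steps, each costing $O(\log n)$ queries. At the end, Lemma 3 gives $D\le14r/k=O(\sqrt r)$.

*Shortest paths.* Finish the scale by $O(\sqrt r)$ applications of Lemma 7, computing the shortest paths as follows.

Keep a feasible integer potential $\pi$, initially zero. Round each positive reduced length down to a power of two, so that only $O(\log r)$ different lengths occur. Run Dijkstra's algorithm with these lengths.

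When a node $u$ is settled at distance $t$, schedule an event at time $t+\lambda$ for each possible length $\lambda$. At that event, find and settle all unsettled out-neighbours of $u$ along arcs of rounded length $\lambda$. Each event costs one query, plus $O(\log n)$ for each node it settles. So a run costs $O(n\log n)$ queries.

Adding the computed distances to $\pi$ keeps it feasible and at least halves every reduced distance from $s$. After $O(\log r)$ runs, $\pi$ is the exact distance function. One more run then gives shortest paths.

A scale therefore costs $O(n\sqrt r\log n\log r)$ queries, and there are $O(\log(rW))$ scales. ∎
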